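\documentclass[11pt]{amsart}
\usepackage{amsthm,amsmath,amssymb,mathrsfs}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{tha}{Theorem A}
\newtheorem*{thb}{Theorem B}
\newtheorem*{thm}{Main Theorem}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\OS}{\mathscr O_S}
\newcommand{\UU}{\mathcal U}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\disc}{disc}

\begin{document}

\title{A Shafarevich theorem for affine hypersurfaces and their critical values}
\author{Claude}
\date{Autonomous unpublished manuscript}

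\begin{abstract}
We consider polynomials of given degree, in any number of variables, whose
zero sets have good reduction outside a finite set of places, also at
infinity. We prove that their critical values lie in a finite set up to a
common factor. We then deduce that those with at least one simple critical
point fall into finitely many classes. This extends theorems of
Birch--Merriman and Gy\H ory to several variables.
\end{abstract}

\maketitle

\section{Introduction}

Fix a number field $k$ and a finite set $S$ of its places that includes the
infinite ones, and write $\OS$ for the ring of $S$-integers. A form with
coefficients in $\OS$ defines a smooth hypersurface over $\OS$ exactly when
its discriminant is a unit. The Shafarevich conjecture for hypersurfaces, as
formulated by Javanpeykar and Loughran \cite{JL}, predicts that such
hypersurfaces of given degree and dimension are finite in number up to linear
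isomorphism. The following results treat the smallest dimension and very
large dimensions.

\begin{tha}[Birch--Merriman \cite{BM}]
The binary forms over $\OS$ of degree $d\ge3$ with unit discriminant lie in
finitely many orbits of $\OS^{*}\times\GL_2(\OS)$.
\end{tha}

\begin{thb}[Lawrence--Venkatesh \cite{LV}]
Suppose that $k=\QQ$, that $n$ is sufficiently large, and that $d$ is
sufficiently large in terms of $n$. Then the hypersurfaces of degree $d$ in
$\PP^n$ that are smooth over $\OS$ are not Zariski dense in the space of all
hypersurfaces of degree $d$.
\end{thb}

Theorem A has an affine counterpart, due to Gy\H ory \cite{Gy}: up to
translation, only finitely many monic polynomials in $\ZZ[x]$ have a given
nonzero discriminant. Here we take up the affine problem in any number of
variables. Throughout, $n\ge2$ and $d\ge3$ are integers, and $\mu=(d-1)^n$.

\begin{definition}
Let $f\in\OS[x_1,\dots,x_n]$ have degree $d$, leading form $f_d$, and
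homogenization $F$. We say that $f$ has \textbf{good reduction outside $S$}
if $\disc F$ and $\disc f_d$ both lie in $\OS^{*}$. Two polynomials $f$ and
$g$ are \textbf{$\OS$-equivalent} if $g(x)=\eta f(Ax+b)$ with
$\eta\in\OS^{*}$, $A\in\GL_n(\OS)$, and $b\in\OS^n$.
\end{definition}

Such a polynomial has $\mu$ critical points in $\Qbar^n$, counted with
multiplicity. Their images under $f$ form a multiset of $\mu$ nonzero
\textbf{critical values}. A critical point is \textbf{simple} if it has type
$A$, $D$, or $E$. Nondegenerate critical points are simple, as are all those
of multiplicity at most $7$.

\begin{thm}
Let $\Sigma$ be the set of polynomials of degree $d$ in $n$ variables that
have good reduction outside $S$.
\begin{enumerate}
\item[(a).] Up to multiplication by a common factor, only finitely many
multisets occur as the critical values of an element of $\Sigma$.
\item[(b).] The elements of $\Sigma$ that have at least one simple critical
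point lie in finitely many $\OS$-equivalence classes.
\end{enumerate}
\end{thm}

The polynomials without a simple critical point form a proper Zariski-closed
set, which does not depend on $k$ or $S$. Part (b) therefore gives, for every
$n$ and $d$, the degeneracy of integral points that the Lang--Vojta
conjecture predicts, with an explicit exceptional set. It has the following
two consequences.

\begin{corollary}\label{cor_Z}
Let $D$ and $D'$ be nonzero integers. The polynomials
$f\in\ZZ[x_1,\dots,x_n]$ of degree $d$ that have $\disc F=D$,
$\disc f_d=D'$, and at least one simple critical point lie in finitely many
$\ZZ$-equivalence classes.
\end{corollary}

\begin{corollary}\label{cor_pairs}
Consider pairs consisting of a hypersurface $X$ of degree $d$ and a hyperplane
$H$ in $\PP^n_{\OS}$, such that $X$ and $X\cap H$ are smooth over $\OS$.
Up to linear isomorphism over $k$, there are only finitely many such pairs
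for which some member of the pencil spanned by $X$ and $dH$ has a simple
singular point.
\end{corollary}

We do not know how to remove the hypothesis on critical points in (b), and
we do not prove the Shafarevich conjecture for projective hypersurfaces.
The first task contains the second: if $G$ is a form with unit discriminant
and $d\in\OS^{*}$, then $G+1$ belongs to $\Sigma$.

The projective conjecture is known for plane curves \cite{Fa1}, cubic
surfaces \cite{Sc}, quartic surfaces and cubic fourfolds \cite{An}, and a few
other types, including those of Hodge level at most one \cite{JL}. These
proofs reduce the problem to the unit equation or to abelian varieties.
In general there is the sparsity theorem of Ellenberg, Lawrence, and
Venkatesh \cite{ELV}. Lawrence and Sawin \cite{LS} proved finiteness for
hypersurfaces in abelian varieties, by twisting cohomology with local systems
of rank one. We also use such twists, but combine them with Schmidt's
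Subspace Theorem rather than with $p$-adic periods.

The arithmetic part of the proof passes to a cover on which a boundary divisor
breaks into many components. This device goes back to Faltings \cite{Fa2} and
to Corvaja and Zannier \cite{CZ}; see also \cite{MR} and \cite{GP}. Our covers
come from the homology of the set $f\ne0$, twisted by $f^s$. When some
critical values become much smaller than the others, they determine a
subspace of this homology, and the main point is that the subspace has an
infinite monodromy orbit. To show this we use the shift $s\mapsto s+1$,
familiar from Loeser and Sabbah \cite{LSa}, and an argument with Cauchy
integrals of the kind used for the polynomial moment problem \cite{PM}.

Part (b) follows from (a) by a rigidity statement. Its proof uses the tensor
decomposition of a non-rigid family, as in Viehweg and Zuo \cite{VZ},
together with a vanishing cycle of nonzero period, as in the work of Sun, Yu,
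and Zuo \cite{SYZ} on Calabi--Yau families.

Section \ref{sec_hom} sets up the twisted homology, and Section \ref{sec_mon}
studies its monodromy. Section \ref{sec_dio} contains the diophantine argument
and proves part (a). Section \ref{sec_rig} proves part (b) and the
corollaries.

\section{Critical values and twisted homology}\label{sec_hom}

This section fixes notation and collects the topological facts that will be
needed. We regard $\Qbar$ as a subfield of $\CC$.

\subsection{The critical value map}

Let $\UU$ be the affine variety over $\QQ$ of polynomials $f$ of degree $d$
with $\disc F\cdot\disc f_d\ne0$. Then $\Sigma$ is a set of $S$-integral
points of $\UU$.

For $f\in\UU$ the partial derivatives of $f$ have no common zero at infinity,
so the scheme of critical points is finite and flat of degree $\mu$ over
$\UU$. The elementary symmetric functions $e_1,\dots,e_\mu$ of the critical
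values are therefore regular on $\UU$, and $e_\mu$ vanishes nowhere. Give
$e_i$ degree $i$, and let $\mathcal A$ be the spectrum of the part of degree
zero of $\QQ[e_1,\dots,e_\mu,e_\mu^{-1}]$. The geometric points of
$\mathcal A$ are the multisets of $\mu$ nonzero numbers up to a common
factor, and we obtain a morphism
\[
  \kappa\colon\UU\to\mathcal A\;.
\]
The coordinate ring of $\mathcal A$ is integral over the subring generated by
the functions $b_i=e_i^\mu/e_\mu^i$, because the $\mu$th power of a monomial
of degree zero is a monomial in the $b_i$.

\subsection{Vanishing cycles}

Let $f\in\UU(\CC)$. For small $\epsilon$, the polynomial
$\epsilon^df(x/\epsilon)$ is a small deformation of the isolated singularity
$f_d$, and $f$ has no vanishing cycles at infinity \cite{Br}. Thus the
Picard--Lefschetz theory of \cite[Part~I]{AGV} applies to
$f\colon\CC^n\to\CC$.

Join the regular value $0$ to each critical value $c$ by a smooth arc
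$\gamma_c$ on which $|u|$ increases, in such a way that the arcs meet only at
$0$. Let $L_c$ be the direct sum of the Milnor lattices of the critical points
over $c$. Transport along the arcs gives
\[
  H_{n-1}(f^{-1}(0),\ZZ)=\bigoplus_c L_c\;.
\]
Let $T_c$ be the monodromy of the loop around $c$ determined by $\gamma_c$.

\begin{lemma}\label{lem_conn}
Divide the set of critical values into two nonempty disjoint subsets $I$ and
$I'$. Then there are $c\in I$, $\delta\in L_c$, and $c'\in I'$ such that
$T_{c'}\delta-\delta$ is a nonzero element of $L_{c'}$.
\end{lemma}

\begin{proof}
Distinguished bases of the $L_c$ combine to a distinguished basis for the
singularity $f_d$. The Dynkin diagram of such a basis is connected, by the
theorem of Gabrielov \cite{Ga} and Lazzeri \cite{La}. Hence there are
$c\in I$, $\delta\in L_c$, and $c'\in I'$ such that intersection with $\delta$
is a nonzero linear form on $L_{c'}$. The element $T_{c'}\delta-\delta$ is the
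image of this form under the variation map $L_{c'}^{\vee}\to L_{c'}$, and the
variation map is an isomorphism \cite[\S\,2.3]{AGV}.
\end{proof}

For a polynomial $g$ and a class $\delta\in H_{n-1}(f^{-1}(0),\ZZ)$, put
\[
  \psi_{g,\delta}(u)=\int_{\delta(u)}\frac{g\,dx}{df}\;,
  \qquad dx=dx_1\wedge\dots\wedge dx_n\;,
\]
where $\delta(u)$ is the transport of $\delta$ to $f^{-1}(u)$. This function is
holomorphic near $0$ and continues along every path that avoids the critical
values. If $\delta\in L_c$, then it is integrable on $\gamma_c$
\cite[\S\,10]{AGV}.

\subsection{Twisted homology}

Let $\Lambda=\ZZ[q,q^{-1},(q-1)^{-1}]$, where $q$ is an indeterminate. On
$U_f=\{x\in\CC^n:f(x)\ne0\}$, let $\mathscr L$ be the pull-back under $f$ of
the local system of rank one over $\Lambda$ on $\CC^{*}$ with monodromy $q$.
Define
\[
  H(f)=H_n(U_f,\mathscr L)\;.
\]
The $U_f$ are the fibers of the complement of a relative normal crossings
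divisor in $\PP^n\times\UU$, so the $H(f)$ form a local system $H$ on
$\UU(\CC)$.

Put $U_f(r)=\{0<|f|<r\}$. For small $\epsilon$, the space $U_f(\epsilon)$ is
the product of $f^{-1}(0)$ and a punctured disc. Its twisted homology vanishes
because $q-1$ is invertible. Up to homotopy, $U_f$ arises from it by attaching
$\mu$ cells of dimension $n$, the thimbles over the arcs $\gamma_c$. Once a
branch of $\log u$ is chosen on each arc, every $\delta\in L_c$ thus gives a
class $\Delta(\delta)\in H(f)$, and
\begin{equation}\label{eq_basis}
  \Delta\colon\bigoplus_c L_c\otimes\Lambda\longrightarrow H(f)
  \quad\text{is an isomorphism.}
\end{equation}
The twisted homology in all other degrees is zero.

For $s\in\CC\setminus\ZZ$ we may specialize $q$ to $e^{2\pi is}$ and integrate
the forms $f^sg\,dx$ over twisted cycles. With suitable orientations,
\begin{equation}\label{eq_period}
  \int_{\Delta(\delta)}f^sg\,dx=\int_{\gamma_c}u^s\psi_{g,\delta}(u)\,du
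  \qquad(\delta\in L_c)\;.
\end{equation}
If $\operatorname{Re}s\le-1$, the right-hand side is defined by analytic
continuation in $s$.

Order the critical values so that $|c_1|\le\dots\le|c_\mu|$. For $0<j<\mu$,
let $\UU_j\subseteq\UU(\CC)$ be the open set on which $|c_j|<|c_{j+1}|$. For
$f\in\UU_j$ define
\[
  H_j(f)=H_n(U_f(r),\mathscr L)\;,\qquad|c_j|<r<|c_{j+1}|\;.
\]
By the same description in terms of cells, this is the direct summand of
$H(f)$ of rank $j$ that corresponds in \eqref{eq_basis} to the critical values
with $|c|<r$. A compact cycle in $U_f(r)$ lies in $U_{f'}(r)$ for all $f'$
near $f$. Hence $H_j$ is a local subsystem of $H$ over $\UU_j$.

\section{Monodromy of the small critical values}\label{sec_mon}

This section shows that $H_j$ has infinitely many conjugates. Let $C$ be a
smooth irreducible affine curve over $\Qbar$, let $f\colon C\to\UU$ be a
morphism, and let $p$ be a point of the smooth completion of $C$. The critical
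values of $f$ are algebraic functions on $C$. We denote their orders at $p$ by
\[
  a_1\ge a_2\ge\dots\ge a_\mu\;.
\]
If $a_j>a_{j+1}$, then a punctured neighborhood of $p$ maps into $\UU_j$. The
subsystems $H_j$ for such $j$ filter $H$ near $p$, with one graded piece for
each value $a$ taken by the $a_i$.

\subsection{Local monodromy}

\begin{lemma}\label{lem_local}
Assume that the critical values are rational functions on $C$. Then the
monodromy around $p$ acts on the graded piece belonging to $a$ by $q^aR_a$,
where $R_a$ is an integer matrix whose eigenvalues are roots of unity.
\end{lemma}

\begin{proof}
Let $t$ be a local parameter at $p$, and put $g_t=t^{-a}f_t$. As $t\to0$, the
critical values of $g_t$ tend to $0$, to a nonzero limit, or to $\infty$,
according as $a_i>a$, $a_i=a$, or $a_i<a$. Choose $r<r'$ and a closed
topological disc $D\subseteq\{r\le|u|<r'\}$ that contains the nonzero limits in
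its interior and meets the circle $|u|=r$ in a single point $b$. For small
$t$ the graded piece is
\[
  H_n\bigl(\{0<|g_t|<r'\},\{0<|g_t|\le r\};\mathscr L\bigr)
  \cong H_n\bigl(g_t^{-1}(D),g_t^{-1}(b);\mathscr L\bigr)\;,
\]
by deformation retraction and excision. On $g_t^{-1}(D)$ we have
$\log f_t=a\log t+\log g_t$, and the last term is single-valued. As a local
system in $t$, the graded piece is therefore the tensor product of
$H_n(g_t^{-1}(D),g_t^{-1}(b);\ZZ)$ with a system of rank one and monodromy
$q^a$. This gives the matrix $R_a$.

Now specialize $q$ to $-1\in\CC$. Then $H$ becomes a direct summand of the
homology of an algebraic family, namely of the double covers $y^2=f$ of the
$U_f$. By the monodromy theorem, $R_a$ is quasi-unipotent.
\end{proof}

\subsection{The orbit is infinite}

\begin{proposition}\label{prop_orbit}
Suppose that $a_j>a_{j+1}$, and take a base point of $C(\CC)$ near $p$. Then
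the orbit of $H_j$ under $\pi_1(C(\CC))$ is infinite.
\end{proposition}

\begin{proof}
Suppose that the orbit is finite. After replacing $C$ by a finite cover, we
may assume that the critical values are rational functions and that $H_j$
extends to a local subsystem of $H$ over all of $C(\CC)$. Fix a positive
transcendental real number $s$, and specialize $q$ to $e^{2\pi is}$.

\smallskip
\emph{Step 1: de Rham cohomology.}
Put $K=\Qbar(s)$. Let $M$ be the $n$th cohomology of the complex of
differential forms in $x$ with coefficients in $K(C)[x,1/f]$, for the
differential $\nabla=d+s\,(df/f)\wedge{}$. Write $[g]$ for the class of
$g\,dx$. Let $t\in\Qbar(C)$ be a local parameter at $p$. The derivation
$\vartheta=t\,d/dt$ acts on $M$ through the Gauss--Manin connection:
\[
  \vartheta[g]=[\vartheta g+sg\,\vartheta f/f]\;.
\]
By Deligne's comparison and regularity theorems \cite[II, \S\S\,5--7]{De1},
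this connection has regular singularities, and integration of $f^sg\,dx$
identifies its local system with the dual of $H$. Moreover, the annihilator of
$H_j$ is an algebraic subconnection. Denote its generic fiber by
\[
  N_{\CC}\subseteq M\otimes_{K(C)}\CC(C)\;.
\]
It has dimension $\mu-j$.

\smallskip
\emph{Step 2: descent.}
Let $\widehat M=M\otimes_{K(C)}K((t))$. By Lemma \ref{lem_local}, the exponents
of $\widehat M$ lie in the cosets $a_is+\QQ$, hence in $K$. So $\widehat M$ has
a basis on which $\vartheta$ acts by a constant matrix in Jordan form. Let
$\widehat N\subseteq\widehat M$ be the $K((t))$-span of the generalized
eigenvectors of $\vartheta$ whose eigenvalues lie in $a_is+\QQ$ for some $i>j$.
Distinct integers $a$ give distinct cosets $as+\QQ$, so $\widehat N$ has
dimension $\mu-j$. The connection $N_{\CC}$ is dual to $H/H_j$, so its
exponents lie in these same cosets. Therefore
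\[
  N_{\CC}\otimes\CC((t))=\widehat N\otimes\CC((t))\;.
\]
The ratios of the Pl\"ucker coordinates of this subspace, taken in a basis of
$M$, lie in $\CC(C)\cap K((t))$. This field is $K(C)$, because $K((t))$ and
$\CC$ are linearly disjoint over $K$. Hence $N=M\cap\widehat N$ has dimension
$\mu-j$ over $K(C)$ and spans $N_{\CC}$.

\smallskip
\emph{Step 3: the shift.}
Let $g\mapsto g^{\tau}$ denote the substitution $s\mapsto s+1$, which leaves
$\Qbar(C)$ and the $x_i$ fixed. For every form $\alpha$ we have
$f\cdot(\nabla\alpha)^\tau=\nabla(f\alpha^\tau)$. So
\[
  \tau[g]=[fg^\tau]
\]
defines a semilinear bijection of $M$, and it commutes with $\vartheta$. It
extends to $\widehat M$ by acting on the coefficients of Laurent series. It
takes a generalized eigenvector with eigenvalue $as+\beta$, $\beta\in\QQ$, to
one with eigenvalue $as+a+\beta$. Thus $\tau\widehat N=\widehat N$, and
\begin{equation}\label{eq_shift}
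  \tau N=N\;.
\end{equation}

\smallskip
\emph{Step 4: a basis that does not involve $s$.}
Let $P=\Qbar(C)[x]$. We claim that $N$ has a basis $[g_1],\dots,[g_{\mu-j}]$
with all $g_i\in P$. Start from any basis and clear denominators in $s$. For
some $r$, each basis vector then has the shape
\[
  m=\sum_{\nu=0}^{r-1}s^\nu[h_\nu]\;,\qquad h_\nu\in P[1/f]\;.
\]
By \eqref{eq_shift} we may apply a high power of $\tau$ to the whole basis,
and so assume that $h_\nu\in f^rP$. Let $h\in f^rP$ and $1\le l\le r$. Choose
an $(n-1)$-form $\alpha$ with coefficients in $P$ such that
$d\alpha=f^{-l}h\,dx$. Then
\[
  \nabla(f^l\alpha)=h\,dx+(s+l)f^{l-1}df\wedge\alpha\;,
\]
so $[h]/(s+l)$ is the class of an element of $P$. By partial fractions, the
same holds for $m/((s+1)\cdots(s+r))$. This proves the claim.

\smallskip
\emph{Step 5: moments.}
By \eqref{eq_shift}, the classes $[f^eg_i]=\tau^e[g_i]$ lie in $N$ for all
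$e\ge0$. Specialize to a complex point of $C$ near $p$ at which the $g_i$ are
defined and their classes are linearly independent. Let $I$ consist of the $j$
smallest critical values there, and $I'$ of the others. For $c\in I$ and
$\delta\in L_c$ we have $\Delta(\delta)\in H_j$, so \eqref{eq_period} gives
\[
  \int_{\gamma_c}u^e\,u^s\psi_{g_i,\delta}(u)\,du=0\qquad\text{for all $e\ge0$.}
\]
Hence the Cauchy integral of $u^s\psi_{g_i,\delta}$ along $\gamma_c$ vanishes
near infinity, and so on the connected set $\CC\setminus\gamma_c$. Its jump
across $\gamma_c$ is $u^s\psi_{g_i,\delta}$. Therefore $\psi_{g_i,\delta}$
vanishes identically.

Now choose $c$, $\delta$, and $c'$ as in Lemma \ref{lem_conn}, and put
$\delta'=T_{c'}\delta-\delta$. By analytic continuation,
$\psi_{g_i,\delta'}=0$ for all $i$. By \eqref{eq_period}, the cycle
$\Delta(\delta')$ is annihilated by all the $[g_i]$. These span the annihilator
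of $H_j$, so $\Delta(\delta')\in H_j$. But $\delta'$ is a nonzero element of
$L_{c'}$ with $c'\in I'$, and this contradicts \eqref{eq_basis}.
\end{proof}

\section{Finiteness of the critical values}\label{sec_dio}

This section turns Proposition \ref{prop_orbit} into a height inequality.
For a Cartier divisor $D$ we write $\lambda_{D,v}$ for a local Weil function,
$m_S(\cdot,D)=\sum_{v\in S}\lambda_{D,v}$ for the proximity function, and $h_D$
for the height. The last two are normalized so that they do not change when $k$
is enlarged and $S$ is replaced by the set of places above it.

\subsection{Divisors that split in a cover}

We need Schmidt's Subspace Theorem in the following form; see \cite[\S\,2]{RV}.

\begin{theorem}\label{thm_sub}
Let $Y$ be a projective variety over $k$, let $L$ be a very ample divisor on
$Y$, and let $\mathcal B_1,\dots,\mathcal B_r$ be bases of $H^0(Y,L)$. Put
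$\ell=h^0(Y,L)$. Then
\[
  \sum_{v\in S}\max_i\sum_{\sigma\in\mathcal B_i}\lambda_{(\sigma),v}(y)
  \le(\ell+1)h_L(y)+O(1)
\]
for all $y\in Y(k)$ outside a proper Zariski-closed subset.
\end{theorem}

The next statement is a version in any dimension of the filtration argument
of \cite{CZ}.

\begin{proposition}\label{prop_split}
Let $W$ be a smooth projective geometrically integral variety over $k$ of
dimension $m\ge1$. Let $Z$ be a divisor on $W$ with simple normal crossings,
$E$ a geometrically irreducible component of $Z$, and $L$ a very ample divisor.
For every $\epsilon>0$ there is an integer $r_0$ with the following property.

Let $\pi\colon W'\to W$ be a finite Galois cover over a number field
$k'\supseteq k$, \'etale over $W\setminus Z$, with $W'$ normal and
geometrically integral. If $\pi^{-1}(E)$ has at least $r_0$ geometric
irreducible components, then
\[
  m_S(w,E)\le\epsilon\,h_L(w)+O(1)
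\]
for all $w\in\pi(W'(k'))$ outside a proper Zariski-closed subset of $W$.
\end{proposition}

\begin{proof}
Fix positive integers $T\ge4/\epsilon$ and $c$ such that $cL+E$ is very ample.
We show that any
\[
  r_0>2mT(1+cT)^{m-1}\,\frac{L^{m-1}\cdot E}{L^m}
\]
will do. We may enlarge $k'$ so that the components $E_1,\dots,E_r$ of
$\pi^{-1}(E)$ are defined over it.

Near any of its points, $W'$ is analytically a quotient of a cover obtained by
extracting roots of the local equations of the components of $Z$. In that
cover the preimage of $E$ is smooth. So $\pi^{-1}(E)$ is locally irreducible,
and the $E_i$ are disjoint. Hence $\pi^{*}E=D_1+\dots+D_r$, where $D_i$ is an
effective Cartier divisor with support $E_i$. Put $L'=\pi^{*}L$. The Galois
group permutes the $D_i$ transitively, so
\[
  L'^{\,m-1}\cdot D_i=\frac{\deg\pi}{r}\,L^{m-1}\cdot E\;.
\]

Let $N$ be large and $0\le l<TN$. The quotient of $H^0(W',NL'-lD_i)$ by
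$H^0(W',NL'-(l+1)D_i)$ embeds in $H^0(D_i,\pi^{*}(NL-lE))$. The latter space
embeds in $H^0(D_i,(1+cT)NL')$: multiply by a section of
$l(cL+E)+c(TN-l)L$ that does not vanish on $E$, and note that $D_i$ has no
embedded points because $W'$ is normal. So the codimension of
$H^0(W',NL'-TND_i)$ in $H^0(W',NL')$ is at most
\[
  TN\cdot\frac{((1+cT)N)^{m-1}}{(m-1)!}\cdot
  \frac{\deg\pi}{r}\,(L^{m-1}\cdot E)\,(1+o(1))\;.
\]
On the other hand $\ell=h^0(W',NL')$ is asymptotic to $N^m(\deg\pi)L^m/m!$.
By the choice of $r_0$, we can fix $N$ so that $NL'$ is very ample and these
codimensions are at most $\ell/2$.

For each $i$ choose a basis $\mathcal B_i$ of $H^0(W',NL')$ in which at least
half of the sections vanish on $TND_i$. Since the $D_i$ are disjoint, for each
place $v$ we have
\[
  \frac{TN\ell}{2}\lambda_{\pi^{*}E,v}
  \le\frac{TN\ell}{2}\max_i\lambda_{D_i,v}+O(1)
  \le\max_i\sum_{\sigma\in\mathcal B_i}\lambda_{(\sigma),v}+O(1)\;.
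\]
Sum over the places above $S$ and apply Theorem \ref{thm_sub}. This gives the
required inequality, since $2(\ell+1)/(T\ell)\le4/T\le\epsilon$.
\end{proof}

\subsection{Proof of part (a) of the Main Theorem}

Let $V$ be an irreducible component of the Zariski closure of $\Sigma$ in
$\UU_{\Qbar}$. Then $\Sigma\cap V$ is dense in $V$. It suffices to show that
$\kappa$ is constant on $V$, so suppose that it is not.

\smallskip
\emph{A model.}
Consider the algebraic closure in $\Qbar(V)$ of the function field of
$\overline{\kappa(V)}$. By generic topological triviality and resolution of
singularities, it has a smooth projective model $W$ with the following
properties. There are a simple normal crossings divisor $Z$ on $W$, a smooth
dense open subset $V^\circ\subseteq V$, and a morphism
\[
  \rho\colon V^\circ\to W^\circ=W\setminus Z
\]
that is a topological fiber bundle with connected fibers. Furthermore $\kappa$
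factors through a morphism $W^\circ\to\mathcal A$. For a fixed closed embedding
$\mathcal A\subseteq\mathbb A^\nu$, this morphism extends to a generically
finite morphism from $W$ onto its image in $\PP^\nu$. Enlarge $k$ so that all
of these objects, and the components of $Z$, are defined over $k$; the set
$\Sigma$ is left unchanged.

Let $B$ be the pull-back to $W$ of the hyperplane at infinity. It is a big
effective divisor supported on $Z$. The coordinates of the points of
$\kappa(\Sigma)$ have bounded denominators outside $S$, so
\begin{equation}\label{eq_int}
  h_B(w)=m_S(w,B)+O(1)\qquad\text{for $w\in\rho(\Sigma\cap V^\circ)$.}
\end{equation}
Fix a very ample divisor $L$ on $W$, a component $E$ of $B$, and $\epsilon>0$.
We will prove that
\begin{equation}\label{eq_small}
  m_S(w,E)\le\epsilon\,h_L(w)+O(1)
\end{equation}
for all $w\in\rho(\Sigma\cap V^\circ)$ outside a proper Zariski-closed subset.

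\smallskip
\emph{The subspace attached to $E$.}
Some regular function on $\mathcal A$ has a pole along $E$, and hence so does
some $b_i$. Let $E^\circ$ be the complement in $E$ of the other components of
$Z$ and of the other components of the divisors of the nonzero $b_i$. Near a
point of $E^\circ$, with $t$ a local equation of $E$, each nonzero $b_i$ is a
unit times a power of $t$. Scale the critical values so that their product is
$1$. The Newton polygon then shows that $|c_i|\asymp|t|^{a_i}$, where the
rational numbers $a_1\ge\dots\ge a_\mu$ do not depend on the point and are not
all equal. Choose $j$ with $a_j>a_{j+1}$. There is then a connected open
neighborhood $\Omega$ of $E^\circ(\CC)$ such that
$\Omega^{*}=\Omega\setminus E$ lies in $W^\circ$ and
$\rho^{-1}(\Omega^{*})\subseteq\UU_j$.

Take a base point in the connected set $\rho^{-1}(\Omega^{*})$, and put
$\Gamma=\pi_1(V^\circ(\CC))$. The map $\Gamma\to\pi_1(W^\circ(\CC))$ is
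surjective. The image $\Gamma_E$ of $\pi_1(\rho^{-1}(\Omega^{*}))$ in $\Gamma$
contains the kernel of this map, and maps onto the image of
$\pi_1(\Omega^{*})$. The group $\Gamma_E$ stabilizes $H_j$.

By contrast, the orbit of $H_j$ under $\Gamma$ is infinite. Indeed, choose a
curve in $W$ over $\Qbar$ that meets $E^\circ$ and is not contained in $Z$, and
then a curve in $V^\circ$ that dominates it. Proposition \ref{prop_orbit}
applies to the normalization of the latter curve, at a point $p$ lying over
$E^\circ$.

\smallskip
\emph{The cover.}
Let $r_0$ be as in Proposition \ref{prop_split}, and take $r_0$ distinct
translates of $H_j$. They are direct summands of the same rank of a free module
over the finitely generated domain $\Lambda$. Hence they remain distinct modulo
a suitable maximal ideal $\mathfrak p$. The field $\Lambda/\mathfrak p$ is
finite. Let $O$ be the $\Gamma$-orbit of $H_j/\mathfrak pH_j$; it is a finite
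set with at least $r_0$ elements.

The kernel of $\Gamma\to\pi_1(W^\circ(\CC))$ is normal and fixes one element
of $O$, so it fixes all of them. Thus $\pi_1(W^\circ(\CC))$ acts transitively
on $O$, and the image of $\pi_1(\Omega^{*})$ has a fixed point. Let $G$ be the
resulting permutation group, and let $\pi\colon W'\to W$ be the normalization
of $W$ in the corresponding Galois cover of $W^\circ$. The image of
$\pi_1(\Omega^{*})$ has index at least $r_0$ in $G$, so $\pi^{-1}(\Omega^{*})$
has at least $r_0$ connected components. Since $W'$ is normal, so does
$\pi^{-1}(\Omega)$. Each of them meets $\pi^{-1}(E^\circ)$. Therefore
$\pi^{-1}(E)$ has at least $r_0$ irreducible components.

Let $\UU'\to\UU$ be the finite \'etale Galois cover that trivializes
$H/\mathfrak pH$. A connected component of the preimage of $V^\circ$ in $\UU'$
maps to $W'$ over $W$, because its fundamental group acts trivially on $O$.
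These covers and maps are defined over a number field. By the Chevalley--Weil
theorem \cite[\S\,4.2]{Se}, all points of $\UU'$ above $\Sigma$ are rational
over a single number field $k'$. Hence, for $k'$ large enough,
$\rho(\Sigma\cap V^\circ)\subseteq\pi(W'(k'))$. Proposition \ref{prop_split}
now gives \eqref{eq_small}.

\smallskip
\emph{Conclusion.}
Since $B$ is big, there is a constant $c$ with $h_L\le c\,h_B+O(1)$ outside a
proper closed subset of $W$. Combine this with \eqref{eq_int}, and with
\eqref{eq_small} for all components of $B$ and small $\epsilon$. We find that
$h_L$ is bounded on $\rho(\Sigma\cap V^\circ)$ outside a proper closed subset.
By Northcott's theorem, $\rho(\Sigma\cap V^\circ)$ is not dense in $W$. This is
a contradiction.\qed

\section{Families with constant critical values}\label{sec_rig}

This section shows that one simple critical point makes a family with constant
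critical values trivial, and then completes the proofs.

\subsection{Rigidity}

\begin{proposition}\label{prop_rigid}
Let $C$ be a smooth connected complex algebraic curve, and let $w\mapsto f_w$
be a morphism $C\to\UU_{\CC}$. Assume that the critical values of $f_w$ do not
depend on $w$, and that $f_w$ has a simple critical point for general $w$. Then
the $f_w$, for $w$ in a dense open subset of $C$, differ only by affine changes
of variables.
\end{proposition}

\begin{proof}
After shrinking $C$ and passing to a finite cover, we have a family $x(w)$ of
simple critical points of constant type. Let $c$ be its critical value, and let
$B\subseteq\CC$ be the set of regular values.

For $(u,w)\in B\times C$ put
\[
  \Phi(x,z)=z^{2d}\bigl(f_w(x/z^2)-u\bigr)\;.
\]
This polynomial is weighted homogeneous of degree $2d$, where the $x_i$ have
weight $2$ and $z$ has weight $1$. Its only critical point is the origin,
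because $u$ is a regular value and the leading form of $f_w$ is nonsingular.
The $2d$th roots of unity act on $Y=\{\Phi=1\}$. The form
$\omega=dx\wedge dz/d\Phi$ transforms by the character
$\zeta\mapsto\zeta^{2n+1}$, which is nontrivial because $2n+1$ is odd. Let
$\HH$ be the corresponding eigenspace of $H^n(Y,\CC)$.

We use Steenbrink's description \cite{St} of this cohomology. The space $\HH$
is pure, and forms a polarizable complex variation of Hodge structure on
$B\times C$. The successive graded pieces of its Hodge filtration are the parts
of degree $0,2d,4d,\dots$ of the Jacobian ring of $\Phi$, via
$g\mapsto[g\omega]$. In particular, $[\omega]$ spans the smallest nonzero step.
Put $\alpha=(2n+1)/(2d)$, and let a dot denote differentiation along $C$. The
covariant derivative of $[\omega]$ along $C$ is $-\alpha[\dot\Phi\omega]$.

By Deligne's semisimplicity theorem \cite[\S\,1]{De2}, $\HH$ is a direct sum of
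subvariations with irreducible monodromy. The line spanned by $[\omega]$ is a
step of the Hodge filtration, so it lies in one summand $\HH_0$. As an
irreducible representation of $\pi_1(B)\times\pi_1(C)$, the space $\HH_0$ is
isotypic under $\pi_1(C)$.

We claim that $\pi_1(C)$ acts on $\HH_0$ through a finite group. Let
$C_0\subseteq C$ be a compact subsurface onto which $C$ retracts. For $u$ close
to $c$, the Milnor lattices of the points $x(w)$, taken in the fiber over $u$,
form a local system $L$ on $C_0$. Its monodromy preserves the Seifert form. For
a simple singularity the symmetrization of this form is definite, so the
monodromy of $L$ is finite.

The map $(x,z)\mapsto x/z^2$ presents $Y\cap\{z\ne0\}$ as a cyclic cover of
$U_{f_w-u}$, and $\omega$ is a constant multiple of the pull-back of
$(f_w-u)^{-\alpha}dx$. The twisted cycles $\Delta(\delta)$ with $\delta\in L$
and $s=-\alpha$, formed along the segment from $u$ to $c$, therefore give a map
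of local systems $L\to\HH_0^{\vee}$ on $\{u\}\times C_0$. Since $\HH_0$ is
isotypic, the claim will follow if this map is nonzero for some $u$.

Fix $w$. For $\delta\in L$ there is a convergent expansion
\[
  \psi_{1,\delta}(v)=\sum_\beta b_\beta(v-c)^{\beta-1}\;,
\]
in which $\beta$ runs over rational numbers greater than $(n-1)/2$. For some
$\delta$ it is not zero. Both facts follow from the weighted homogeneous normal
form of a simple singularity: the weights have sum greater than $(n-1)/2$, and
the monomial $1$ gives a nonzero class in the cohomology of the Milnor fiber.
By \eqref{eq_period} and Euler's beta integral, the period of $\omega$ over
$\Delta(\delta)$ is a series whose terms are nonzero constant multiples of
\[
  b_\beta\,\frac{\Gamma(1-\alpha)\Gamma(\beta)}{\Gamma(\beta+1-\alpha)}\,
  (u-c)^{\beta-\alpha}\;.
\]
Here $\alpha\notin\ZZ$, and $\beta+1-\alpha>(n+1)/2-(2n+1)/6>0$. So none of
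the gamma factors vanishes, and the period is a nonzero function of $u$. This
proves the claim.

By the theorem of the fixed part \cite{Sch}, the Hodge filtration of $\HH_0$ is
flat along $C$. Hence $[\dot\Phi\omega]$ is a multiple of $[\omega]$, which
means that $\dot\Phi$ lies in the Jacobian ideal of $\Phi$. Compare degrees,
eliminate $z\,\partial\Phi/\partial z$ by Euler's relation, and set $z=1$. The
result is
\[
  \dot f=\sum_{i=1}^n\ell_i\frac{\partial f}{\partial x_i}+\lambda(f-u)\;,
\]
where the $\ell_i$ are polynomials of degree at most $1$ and $\lambda\in\CC$.
At $x(w)$ the left-hand side is the derivative of the critical value, which is
zero. So $\lambda(c-u)=0$, and $\lambda=0$. Thus the family is everywhere
tangent to the orbits of the affine group. On a dense open subset of $C$ the
$\ell_i$ can be chosen holomorphic in $w$, and integrating the vector field
$\sum\ell_i\,\partial/\partial x_i$ gives the proposition.
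\end{proof}

\subsection{Proof of part (b) of the Main Theorem}

Let $\mathcal G$ be the group of substitutions $f\mapsto\eta f(Ax+b)$. A smooth
hypersurface of degree at least $3$ has only finitely many linear automorphisms.
So $\mathcal G$ acts on $\UU$ with finite stabilizers, and all its orbits are
closed. The set $\UU^{\mathrm s}\subseteq\UU$ of polynomials with a simple
critical point is Zariski open, since simple singularities deform only to
simple ones.

Let $V$ be an irreducible component of the closure of
$\Sigma\cap\UU^{\mathrm s}$ in $\UU^{\mathrm s}_{\Qbar}$. By part (a), $\kappa$
is constant on $V$. Any two points of $V$ lie on the image of a smooth connected
curve. After passing to a finite cover of the curve, we can rescale the
polynomials so that their critical values are constant. By Proposition
\ref{prop_rigid}, and because orbits are closed, the two points lie in the same
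orbit. Hence $\Sigma\cap\UU^{\mathrm s}$ meets only finitely many orbits of
$\mathcal G(\Qbar)$.

It remains to bound the twists of a given $f\in\Sigma$, which we do as in
\cite{JL}. For $g,g'\in\Sigma$, let $I(g,g')$ be the scheme of linear
isomorphisms between the associated projective hypersurfaces that preserve the
hyperplane at infinity. By a theorem of Benoist (\cite{Be}; see
\cite[\S\,2.1]{JL}), it is finite over $\OS$. Choose a finite set
$S'\supseteq S$ such that $I(f,f)$ is \'etale over $\mathscr O_{S'}$.

Let $g\in\Sigma$ lie in the geometric orbit of $f$. Every nonempty geometric
fiber of $I(f,g)$ is isomorphic to the corresponding fiber of $I(f,f)$. So
$I(f,g)$ is unramified over $\mathscr O_{S'}$, and it has a point over an
extension of $k$ of bounded degree that is unramified outside $S'$. By the
Hermite--Minkowski theorem, one finite Galois extension $k'/k$ serves for all
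$g$. The set $H^1(\operatorname{Gal}(k'/k),I(f,f)(k'))$ is finite, so these $g$
lie in finitely many orbits of $\mathcal G(k)$.

Finally, a $k$-point of the finite scheme $I(g,g')$ extends to an $\OS$-point.
It then gives $g'(x)=\eta g(Ax+b)$ with $A\in\GL_n(\OS)$, $b\in\OS^n$, and
$\eta\in k^{*}$. Neither polynomial vanishes modulo a prime of $\OS$, so $\eta$
is a unit.\qed

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{cor_Z}]
Apply the Main Theorem with $S$ consisting of the infinite place and the primes
that divide $DD'$. It is then enough to treat the polynomials
$g(x)=\eta f(Ax+b)$ with $f$ fixed and $\eta$, $A$, $b$ rational. Comparison of
the two discriminants gives
\[
  |\eta|^{n+1}|\det A|^d=|\eta|^{n}|\det A|^d=1\;.
\]
Up to $\ZZ$-equivalence we may therefore assume that $\eta=\det A=1$. The
homogenization of $g$ is then $F\circ R$, where $R\in\SL_{n+1}(\QQ)$ is the
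matrix of $x\mapsto Ax+b$.

The $\SL_{n+1}$-orbit of the nonsingular form $F$ is closed, and its stabilizer
is finite. By Borel and Harish-Chandra \cite[Thm.~6.9]{BH}, the integral points
of this orbit form finitely many $\SL_{n+1}(\ZZ)$-orbits. So the matrices $R$
lie in finitely many left cosets of $\SL_{n+1}(\ZZ)$. If $R$ and $R'$ lie in
the same coset, then $R^{-1}R'$ is an integral affine transformation, and the
corresponding polynomials are $\ZZ$-equivalent.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_pairs}]
Enlarge $S$ so that $\OS$ is a principal ideal domain. After a change of
coordinates over $\OS$, the hyperplane $H$ is the hyperplane at infinity, and
$X$ is defined by some $f\in\Sigma$. The members of the pencil other than $dH$
are the closures of the level sets of $f$, and they are smooth along $H$. The
hypothesis therefore says that $f$ has a simple critical point, and part (b) of
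the Main Theorem applies.
\end{proof}

\end{document}
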